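\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hull}[1]{\langle #1\rangle}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HD}{HD}

\title{Weak $\eps$-nets for convex sets and acyclic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
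\maketitle

\begin{abstract}
A \emph{weak $\eps$-net} for a finite set $P\subset\R^d$ is a set of points that meets every convex set containing at least $\eps|P|$ points of $P$. For fixed $d$, the known lower bounds on the size of such nets exceed $1/\eps$ only by logarithmic factors, and a near-linear upper bound has long been expected. We show that there is no such upper bound in any dimension $d\ge3$. Weak $\eps$-nets may need $\Omega(\eps^{-3/2})$ points in $\R^3$ and $\Omega(\eps^{-2})$ points in $\R^4$, and in $\R^d$ the exponent is at least $\sqrt{2d}-5/2$. We also settle the topological form of the problem. If the nerve of a family is $d$-Leray, then its transversal number is at most a constant times the $d$th power of its fractional transversal number, and the exponent $d$ is best possible, even for good covers. As applications, we bound the transversal numbers of acyclic families and obtain lower bounds on the Hadwiger--Debrunner numbers whose exponent grows with the dimension.
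\end{abstract}

\section{Introduction}

The \emph{transversal number} $\tau(\F)$ of a finite family $\F$ of non-empty sets is the least number of points needed to meet all its members. The \emph{fractional transversal number} $\tau^*(\F)$ is the least total weight of a non-negative weighting of finitely many points that gives weight at least $1$ to every member. A Helly-type theorem tells us when $\tau(\F)=1$. To go further and pierce a family with few points, the standard method, due to Alon and Kleitman~\cite{AK}, first bounds $\tau^*$ and then bounds $\tau$ in terms of $\tau^*$. The second step is the \emph{weak $\eps$-net problem}: given that every member has measure at least $\eps=1/\tau^*$ for some probability measure, how many points are needed? In this paper we prove that the answer is polynomially larger than $1/\eps$ for convex sets in dimension three and higher, and we determine its order of magnitude for families with $d$-Leray nerves.

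\subsection{Our results}

A set $N\subset\R^d$ is a \emph{weak $\eps$-net} for a finite set $P\subset\R^d$ if it meets $\conv S$ for every $S\subseteq P$ with $|S|\ge\eps|P|$. For $0<\eps\le1$, let $w_d(\eps)$ be the smallest integer such that every finite set in $\R^d$ has a weak $\eps$-net with at most $w_d(\eps)$ points. Our main result is the following.

\begin{theorem}\label{thm:convex}
\begin{itemize}
\item[(i)] We have $w_3(\eps)=\Omega(\eps^{-3/2})$.
\item[(ii)] For every integer $s\ge2$ there is a constant $c_s>0$ such that $w_d(\eps)\ge c_s\,\eps^{-s}$ whenever $d\ge\frac{s(s+3)}2-1$.
\end{itemize}
\end{theorem}

\noindent
Thus the exponent is at least $2$ in $\R^4$, at least $3$ in $\R^8$, and at least $\sqrt{2d}-5/2$ in $\R^d$. The point sets are explicit. In $\R^4$, up to scaling the axes, the set is
\[
\{(x,\,y,\,x^2,\,xy) \mid x,y \text{ integers},\ 0\le x<k,\ 0\le y<2k\}.
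\]
It has $2k^2$ points, and $\Omega(k^2)$ points are needed to meet all convex sets that contain $k/2$ of them. Up to a constant factor, no net is better than the set itself.

These examples are Euclidean versions of a topological one, and in the topological setting we can match the lower bound. The \emph{nerve} $\N(\F)$ is the simplicial complex whose faces are the sub-families of $\F$ with a common point, together with the empty sub-family. A simplicial complex is \emph{$d$-Leray} if all its induced sub-complexes have trivial reduced homology in dimension $d$ and higher. A \emph{good cover} is a finite family of open sets in which every non-empty intersection of members is contractible.

\begin{theorem}\label{thm:leray}
Let $d\ge1$.
\begin{itemize}
\item[(i)] There is a constant $C_d$ such that $\tau(\F)\le C_d\,\tau^*(\F)^d$ for every finite family $\F$ of non-empty sets whose nerve is $d$-Leray.
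\item[(ii)] For every prime power $q$ there is a good cover $\F$ in a compact polyhedron of dimension $d-1$ such that $\tau^*(\F)\le3q$ and $\tau(\F)>q^d/8$. Its nerve is $d$-Leray, and is also the nerve of a good cover in $\R^{2d-1}$.
\end{itemize}
\end{theorem}

\noindent
We draw two consequences in Section~\ref{sec:applications}.
\begin{itemize}
\item[(a)] For the acyclic families of Colin de Verdi\`ere, Ginot and Goaoc~\cite{CGG}, we have $\tau=O((\tau^*)^{h-1})$, where $h$ is their bound on the Helly number. The exponent is optimal when intersections are connected.
\item[(b)] The Hadwiger--Debrunner number $\HD_d(p,q)$ is $\Omega((p/q)^{3/2})$ for $d=3$, and $\Omega((p/q)^{s})$ for $d$ and $s$ as in Theorem~\ref{thm:convex}(ii).
\end{itemize}
Two questions about convex sets remain open. We obtain no new bound in the plane, and we do not know whether the exponent in $\R^d$ grows like $\sqrt d$, like $d$, or at some rate in between.

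\subsection{Relation to previous work}

\paragraph{Weak $\eps$-nets for convex sets.}
Weak nets go back to Haussler and Welzl~\cite{HW}. That $w_d(\eps)$ is finite was shown by B\'ar\'any, F\"uredi and Lov\'asz~\cite{BFL} in the plane, and by Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK} in general, with the bound $O(\eps^{-(d+1)})$. Chazelle et al.~\cite{CEGGSW} and Matou\v{s}ek and Wagner~\cite{MW} proved the bound $\eps^{-d}$ up to logarithmic factors. Rubin~\cite{Rubin2,Rubind} lowered the exponent to $3/2+\gamma$ for $d=2$ and any $\gamma>0$, to $2.558$ for $d=3$, and to $d-1/2$ for $d\ge4$.

For fixed $d$, the best previous lower bound that we know of is $\Omega(\eps^{-1}\log^{d-1}(1/\eps))$, due to Bukh, Matou\v{s}ek and Nivasch~\cite{BMN}. For $\eps$ a small constant, Matou\v{s}ek~\cite{Mat} proved $w_d(\eps)\ge e^{\Omega(\sqrt d)}$. Nets of near-linear size exist for planar sets in convex position and for sets on the moment curve~\cite{CEGGSW,MW,AKNSS}, and the general answer has commonly been expected to be near-linear as well. We refer to~\cite{MW,Rubin2,BK} for discussions of the problem.

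\paragraph{Leray numbers and transversals.}
Nerves of convex sets in $\R^d$, and of good covers in $\R^d$, are $d$-Leray. Kalai and Meshulam~\cite{KM08} and Colin de Verdi\`ere, Ginot and Goaoc~\cite{CGG} bounded the Leray numbers of nerves of families with disconnected intersections, and deduced bounds on Helly numbers. Alon, Kalai, Matou\v{s}ek and Meshulam~\cite{AKMM} showed that a bounded Leray number also makes $\tau$ at most polynomial in $\tau^*$. For good covers in $\R^d$, the exponent $d+1$ follows from Gromov's overlap theorem~\cite{Gromov}; see Holmsen and Hubard~\cite{HH}. We are not aware of an earlier example with bounded Leray number and exponent larger than~$1$. Theorem~\ref{thm:leray} shows that the optimal exponent for $d$-Leray nerves is exactly $d$. In particular, Rubin's bounds cannot be derived from the $d$-Leray property alone.

\paragraph{Techniques.}
Several of our ingredients have close precedents. Choosing a large set at random and then trimming it to avoid the net is in the spirit of Matou\v{s}ek's proof~\cite{Mat}. In lower bounds for range searching, Chazelle~\cite{Chazelle} used random thin slabs, and Erickson~\cite{Erickson} used quadratic liftings of point--line incidences. Our example in $\R^3$ starts from Elekes' grid~\cite{Elekes}. The upper bound uses the greedy construction of~\cite{ABFK}, and a selection lemma for chain maps modelled on the arguments of Gromov~\cite{Gromov} and Karasev~\cite{Karasev}.

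\subsection{Proof outline}

Consider a projective plane of order $q$ and its point--line incidence graph. For each line, and each choice of at least half of its points, take the star that joins the line to the chosen points. These stars intersect in connected sets, and each contains a fraction of about $1/(2q)$ of the points, or more. A transversal can use two kinds of vertices. A line-vertex meets all the stars of that line, but no other star. A point-vertex serves $q+1$ lines, but a star can avoid it by dropping a single leaf. Either way, one vertex does only a fraction $O(q^{-2})$ of the work, so $\tau=\Omega(q^2)$.

To imitate this with convex sets, we start from lines in a real grid and bend them into parabolas by a quadratic map. Each grid point is then a vertex of the convex hull of every line through it, and can be dropped. The map is chosen so that any other point lies in very few hulls. This proves Theorem~\ref{thm:convex}(i). For (ii) we replace lines by thin slabs. A point of the net now records the first and second moments of a measure on a slab. If this measure is spread out, the point lies in the hull of few slabs. If it is concentrated, the point can be avoided by dropping few grid points. The two effects are measured by the volumes of two polar ellipsoids, so their product is bounded independently of the point.

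For the upper bound we map a simplex on the support of the measure into the subdivided nerve, by a chain map that vanishes on $d$-cycles. We then pierce the family greedily. A constant fraction of the greedy steps give linearly independent chains in the image of one sample of $O(\tau^*)$ vertices, and that image has dimension $O((\tau^*)^d)$.

\paragraph{Organization.}
Section~\ref{sec:blocks} contains the preliminaries and the lemma behind all our lower bounds. We apply it to good covers in Section~\ref{sec:covers} and to convex sets in Section~\ref{sec:convex}. Section~\ref{sec:upper} proves the upper bound, and Section~\ref{sec:applications} gives the applications.

\section{Blocks and depth}\label{sec:blocks}

In this section we collect the facts that we use, and reduce lower bounds on transversal numbers to an estimate on a single point.

\subsection{Preliminaries}

We write $[k]=\{1,\dots,k\}$. Homology is taken over $\Q$, although the proof of Theorem~\ref{thm:leray} works over any field. The \emph{order complex} of a finite poset is the simplicial complex of its totally ordered subsets. It is a cone if the poset has a least or a greatest element.

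The function $w_d(\eps)$ is non-increasing in $\eps$. It is non-decreasing in $d$, because the points of a net outside the affine hull of $P$ are useless. The numbers $\tau(\F)$ and $\tau^*(\F)$ depend only on $\N(\F)$: they are the integral and fractional numbers of faces needed to cover its vertices.

Besides the Nerve theorem and the Hopf trace formula, we use the following two facts.

\begin{lemma}[{\cite[Proposition~3.1]{KM06}}]\label{lem:links}
In a $d$-Leray complex, the link of every face has trivial reduced homology in dimension $d$ and higher.
\end{lemma}

\begin{lemma}[{\cite[Section~5.3]{CGG}}]\label{lem:thicken}
The members $A$ of a finite family of sub-complexes of a finite triangulation have open neighborhoods $O(A)$ such that each intersection $O(A_1)\cap\dots\cap O(A_m)$ deformation retracts onto $A_1\cap\dots\cap A_m$. One can take for $O(A)$ the open star of $A$ in the barycentric subdivision.
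\end{lemma}

\subsection{The deletion lemma}

Suppose that we are given finitely many non-empty finite sets, called \emph{blocks}, and that each subset $S$ of a block has a \emph{hull} $\hull S$ in some space $\Gamma$. We assume that $\hull\emptyset=\emptyset$ and that $S\subseteq S'$ implies $\hull S\subseteq\hull{S'}$.

\begin{definition}
The \emph{depth} of a point $z\in\Gamma$ in a block $B$, written $\depth(z,B)$, is the least size of a set $D\subseteq B$ such that $z\notin\hull{B\setminus D}$. A \emph{large part} of $B$ is a subset of size at least $|B|/2$.
\end{definition}

\noindent
For convex hulls, this is the usual halfspace depth.

\begin{lemma}\label{lem:deletion}
Let $B$ be a random block, and let $\theta>0$ be such that
\[
\E\left[\frac{\depth(z,B)}{|B|}\right]\le\theta\qquad\text{for every } z\in\Gamma.
\]
If a set $N\subseteq\Gamma$ meets the hull of every large part of every block, then $|N|>1/(2\theta)$.
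\end{lemma}

\begin{proof}
Suppose that $|N|\le1/(2\theta)$. By linearity of expectation, some block $B$ satisfies
\[
\sum_{z\in N}\depth(z,B)\le|B|/2.
\]
For each $z\in N$, delete from $B$ a set of $\depth(z,B)$ elements as in the definition of depth. What remains is a large part of $B$, and by monotonicity its hull contains no point of $N$.
\end{proof}

\section{A lower bound for good covers}\label{sec:covers}

We first treat the topological example, which is the model for the Euclidean ones. Let $P$ be the set of one-dimensional subspaces of $\mathbb F_q^{d+1}$. We identify a subspace with the set of elements of $P$ that it contains, so a subspace of dimension $j$ has $n_j=(q^j-1)/(q-1)$ elements. Note that $q^{j-1}\le n_j\le2q^{j-1}$ for $j\ge1$.

Let $\Gamma$ be the order complex of the poset of non-zero proper subspaces. It has dimension $d-1$. The blocks are the hyperplanes. For a subset $S$ of a hyperplane, let $L(S)$ be the set of subspaces spanned by non-empty subsets of $S$, and let $\hull S$ be the sub-complex of $\Gamma$ induced by $L(S)$.

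\begin{lemma}\label{lem:good}
Every non-empty intersection of hulls is contractible.
\end{lemma}

\begin{proof}
The intersection of $\hull{S_1},\dots,\hull{S_m}$ is the order complex of $L(S_1)\cap\dots\cap L(S_m)$. Each $L(S_i)$ is closed under sums of subspaces, and hence so is their intersection. If it is not empty, it therefore has a greatest element.
\end{proof}

\begin{lemma}\label{lem:depth-finite}
If $H$ is a uniformly random hyperplane, then $\E[\depth(z,H)/|H|]\le4q^{-d}$ for every point $z$ of the polyhedron $\Gamma$.
\end{lemma}

\begin{proof}
Let $W$ be a vertex of the smallest simplex containing $z$, and let $j$ be the dimension of the subspace $W$. If $z\in\hull S$, then $W$ is spanned by elements of $S$. So the depth of $z$ in $H$ is zero if $W\not\subseteq H$.If $W\subseteq H$, the depth is at most $n_j$, since we can delete all the elements of $W$. This case occurs for $n_{d+1-j}$ of the $n_{d+1}$ hyperplanes. The expectation is thus at most
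\[
\frac{n_{d+1-j}}{n_{d+1}}\cdot\frac{n_j}{n_d}\le\frac{4q^{d-1}}{q^{2d-1}}=4q^{-d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leray}(ii)]
Let $\F$ consist of the hulls of all large parts of hyperplanes. Giving weight $2/n_d$ to each element of $P$ shows that $\tau^*(\F)\le2n_{d+1}/n_d\le2(q+1)\le3q$. Lemmas~\ref{lem:deletion} and~\ref{lem:depth-finite} give $\tau(\F)>q^d/8$.

By Lemma~\ref{lem:good} and the Nerve theorem, each induced sub-complex of $\N(\F)$ is homotopy equivalent to a sub-complex of $\Gamma$. Hence $\N(\F)$ is $d$-Leray. Lemma~\ref{lem:thicken} turns $\F$ into a good cover in $\Gamma$ with the same nerve.

Finally, $\Gamma$ embeds linearly in $\R^{2d-1}$. Take a large simplex that contains it in its interior, and triangulate this simplex so that a subdivision of $\Gamma$ is a sub-complex. Applying Lemma~\ref{lem:thicken} to this triangulation gives a good cover in $\R^{2d-1}$ with nerve $\N(\F)$.
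\end{proof}

\section{Lower bounds for convex sets}\label{sec:convex}

We now prove Theorem~\ref{thm:convex}. Throughout this section, hulls are convex hulls and $k$ is a positive integer.

\subsection{Dimension three}

Put $\lambda=\sqrt2$ and define an injective map $\nu\colon\R^2\to\R^3$ by
\[
\nu(x,y)=(x,\ y-\lambda x^2,\ xy).
\]
Let $P=\nu([k]\times[2k^2])$. For $(a,b)\in[k]\times[k^2]$ we define the block
\[
B_{a,b}=\{\nu(x,ax+b)\mid x\in[k]\}\subseteq P.
\]
There are $k^3$ blocks, each with $k$ points. A point of $P$ belongs to at most $k$ blocks, at most one for each value of~$a$.

\begin{lemma}\label{lem:depth3}
If $B$ is a uniformly random block, then $\E[\depth(z,B)/|B|]\le4k^{-3}$ for every $z\in\R^3$.
\end{lemma}

\begin{proof}
Write $z=(z_1,z_2,z_3)$ and set
\[
m=z_1,\qquad U=z_2+\lambda m^2,\qquad W=z_3-mU.
\]
These three numbers depend only on $z$. Suppose that $z=\sum_xp_x\,\nu(x,ax+b)$ is a convex combination of the points of $B_{a,b}$. Then $m=\sum_xp_xx\ge1$. In terms of the variance $v=\sum_xp_x(x-m)^2$ we have
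\[
z_2=am+b-\lambda(m^2+v),\qquad z_3=a(m^2+v)+bm.
\]
It follows that
\begin{equation}\label{eq:UW}
U=am+b-\lambda v,\qquad W=v\,(a+\lambda m).
\end{equation}

Assume first that $W=0$. Since $a+\lambda m>0$, every such convex combination has $v=0$, and so gives all its weight to one point. Thus $z$ has depth $1$ in the blocks that contain it and depth $0$ in the others. The expectation is at most $(k/k^3)\cdot(1/k)=k^{-3}$.

Assume now that $W\ne0$. It suffices to show that $z$ lies in the convex hull of at most four blocks. By~\eqref{eq:UW}, if $z\in\conv B_{a,b}$, then $m\ge1$ and $(a,b)$ is a zero of the polynomial
\[
g(a,b)=(b+ma-U)(a+\lambda m)-\lambda W.
\]
The two factors in the product have independent linear parts and $W\ne0$, so $g$ is irreducible.

Suppose that $g$ has five integer zeros. Some non-zero polynomial of degree at most $2$ with rational coefficients vanishes at these five points, as there are six coefficients to choose. By B\'ezout's theorem, it is a scalar multiple of $g$. But the coefficients of $a^2$ and $b$ in $g$ are $m$ and $\lambda m$, and their ratio is irrational. This is a contradiction.
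\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}(i)]
A large part of a block contains at least a fraction $1/(4k^2)$ of the $2k^3$ points of $P$. By Lemmas~\ref{lem:deletion} and~\ref{lem:depth3}, we get $w_3(1/(4k^2))>k^3/8$. For $\eps\le1/4$, take $k=\lfloor1/(2\sqrt\eps)\rfloor$ and use the monotonicity of $w_3$.
\end{proof}

\subsection{Higher dimensions}

Fix $s\ge2$ and put $\delta=1/k$. Consider the grid
\[
X=\{1\}\times\{0,\delta,\dots,(k-1)\delta\}^{s-1}\subset\R^s,
\]
whose elements we view as column vectors. For $x\in X$ and $y\in\R$, let
\[
\nu(x,y)=(xx^{\mathsf T},\ yx).
\]
This point lies in the affine space of pairs $(M,w)$, where $M$ is a symmetric $s\times s$ matrix with $M_{11}=1$ and $w\in\R^s$. We identify this space with $\R^d$, where $d=\frac{s(s+1)}2-1+s=\frac{s(s+3)}2-1$. The map $\nu$ is injective, since $x$ is the first column of $xx^{\mathsf T}$ and $y$ is the first coordinate of $yx$. Our point set is
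\[
P=\bigl\{\nu(x,y)\mid x\in X,\ y\in\{0,\delta,\dots,(sk-1)\delta\}\bigr\},\qquad|P|=sk^s.
\]
For $a\in[0,1)^s$ and $x\in X$ we have $0\le a\cdot x<s$. Let $y_a(x)=\delta\lfloor(a\cdot x)/\delta\rfloor$, and define the block
\[
B_a=\{\nu(x,y_a(x))\mid x\in X\}\subseteq P.
\]
It has $k^{s-1}$ points. There are finitely many distinct blocks, and we choose one at random by taking $a$ uniformly in $[0,1)^s$.

Fix a point $z=(M,w)$ that lies in the convex hull of at least one block. Then $M$ is positive semidefinite, so the matrix
\[
G=M+\delta^2I
\]
is positive definite. We bound the probability that $z$ is in the hull of the random block, and then its depth, both in terms of $\det G$. Let $\omega_s$ be the volume of the unit ball of $\R^s$.

\begin{lemma}\label{lem:probability}
The set $A=\{a\in[0,1)^s\mid z\in\conv B_a\}$ has volume at most
\[
\omega_s\,(s+4)^{s/2}\,\delta^s\,(\det G)^{-1/2}.
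\]
\end{lemma}

\begin{proof}
Let $a\in A$, and write $z=\sum_xp_x\,\nu(x,y_a(x))$ as a convex combination. Then $M=\sum_xp_x\,xx^{\mathsf T}$ and $w=\sum_xp_x\,y_a(x)\,x$. For every $u\in\R^s$ we have
\[
u\cdot(w-Ma)=\sum_xp_x\,(y_a(x)-a\cdot x)\,(u\cdot x).
\]
Since $|y_a(x)-a\cdot x|\le\delta$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:regression}
|u\cdot(w-Ma)|\le\delta\Bigl(\sum_xp_x(u\cdot x)^2\Bigr)^{1/2}=\delta\,(u^{\mathsf T}Mu)^{1/2}.
\end{equation}
The two ends of~\eqref{eq:regression} do not involve the weights $p_x$.

Now let $a,a'\in A$ and $u=a-a'$. Applying~\eqref{eq:regression} to both $a$ and $a'$ yields
\[
u^{\mathsf T}Mu=u\cdot(w-Ma')-u\cdot(w-Ma)\le2\delta\,(u^{\mathsf T}Mu)^{1/2},
\]
so $u^{\mathsf T}Mu\le4\delta^2$. Also $\|u\|^2\le s$, and therefore $u^{\mathsf T}Gu\le(s+4)\delta^2$. Hence $A$ lies in a translate of the ellipsoid $\{u\mid u^{\mathsf T}Gu\le(s+4)\delta^2\}$, which has the stated volume.
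\end{proof}

\begin{lemma}\label{lem:depth}
For every $a\in[0,1)^s$ we have
\[
\frac{\depth(z,B_a)}{|B_a|}\le s\,\omega_s\,(4s)^{s/2}\,(\det G)^{1/2}.
\]
\end{lemma}

\begin{proof}
Consider the norm $\|v\|_*=(v^{\mathsf T}G^{-1}v)^{1/2}$ on $\R^s$, and let $D=\{x\in X\mid\|x\|_*^2\le s\}$. If $z=\sum_xp_x\,\nu(x,y_a(x))$ is a convex combination, then
\[
\sum_xp_x\|x\|_*^2=\tr(G^{-1}M)\le s.
\]
So $p_x>0$ for some $x\in D$. Deleting from $B_a$ the points indexed by $D$ thus removes $z$ from the convex hull, and $\depth(z,B_a)\le|D|$.

It remains to bound $|D|$. For $x\in X$, consider the pyramid
\[
R_x=\bigl\{t(x+e)\mid0<t\le1,\ e\in\{0\}\times[0,\delta)^{s-1}\bigr\}.
\]
These pyramids are pairwise disjoint, and each has volume $\delta^{s-1}/s$. All eigenvalues of $G$ are at least $\delta^2$, so the vectors $e$ above satisfy $\|e\|_*\le\|e\|/\delta\le\sqrt s$. Hence, for $x\in D$, the pyramid $R_x$ lies in the ellipsoid $\{v\mid\|v\|_*\le2\sqrt s\}$. Comparing volumes gives
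\[
|D|\,\delta^{s-1}/s\le\omega_s\,(4s)^{s/2}\,(\det G)^{1/2}.
\]
Since $|B_a|=\delta^{-(s-1)}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}(ii)]
The depth of $z$ in $B_a$ is zero unless $a\in A$. When we multiply the bounds of Lemmas~\ref{lem:probability} and~\ref{lem:depth}, the determinant cancels:
\[
\E\left[\frac{\depth(z,B_a)}{|B_a|}\right]\le\kappa_s\,k^{-s},\qquad\text{where }\kappa_s=s\,\omega_s^2\,\bigl(4s(s+4)\bigr)^{s/2}.
\]
This also holds, trivially, if $z$ lies in the hull of no block.

A large part of a block contains at least a fraction $1/(2sk)$ of the points of $P$. By Lemma~\ref{lem:deletion},
\[
w_d\Bigl(\frac1{2sk}\Bigr)>\frac{k^s}{2\kappa_s}.
\]
For $\eps\le1/(2s)$, take $k=\lfloor1/(2s\eps)\rfloor\ge1/(4s\eps)$. For larger $\eps$, use $w_d(\eps)\ge1$. The statement for larger $d$ follows by monotonicity.
\end{proof}

\begin{remark}
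The lower bounds also hold for point sets in general position. Indeed, suppose that a sequence of perturbations of $P$ converges to $P$, and that each has a weak $\eps$-net of size at most $T$. We may assume that each net lies in the convex hull of its point set. A subsequence of these nets then converges to a weak $\eps$-net for $P$ of size at most $T$.
\end{remark}

\section{Transversals of families with a Leray nerve}\label{sec:upper}

In this section we prove Theorem~\ref{thm:leray}(i). Let $\F$ be a non-empty finite family of non-empty sets whose nerve is $d$-Leray, where $d\ge1$.

Let $Q$ be the poset of all faces of $\N(\F)$, including the empty face, and let $K$ be its order complex. The \emph{label} of a non-empty simplex of $K$ is its least element. Passing to a face of a simplex can only enlarge the label. For an upward closed set $\U\subseteq Q$, the simplices with label in $\U$ therefore form a sub-complex $K_\U$, which is the order complex of $\U$. We write $K_\alpha$ for the sub-complex of simplices whose label contains $\alpha$, and $K_{>\alpha}$ for those whose label strictly contains $\alpha$. The complex $K_\alpha$ is a cone with apex $\alpha$.

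All chain complexes below are augmented. We say that a simplex \emph{appears} in a chain if its coefficient is not zero.

\subsection{A chain map of small rank}

The Leray condition is used only in the next lemma.

\begin{lemma}\label{lem:upset}
For every upward closed set $\U\subseteq Q$ we have $H_d(K_\U)=0$.
\end{lemma}

\begin{proof}
If $\emptyset\in\U$, then $K_\U=K$ is a cone. Otherwise, add to $\U$ the missing non-empty faces one at a time, in order of non-increasing size. Adding $\alpha$ attaches a cone over $K_{>\alpha}$, which is the barycentric subdivision of the link of $\alpha$. By Lemma~\ref{lem:links} we have $H_d(K_{>\alpha})=0$, so the Mayer--Vietoris sequence shows that each step is injective on $H_d$. The last complex is the barycentric subdivision of $\N(\F)$, whose $d$th homology group is zero.
\end{proof}

\begin{lemma}\label{lem:basis}
There is a set $\T$ of $d$-simplices of $K$ such that
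\begin{itemize}
\item[(i)] for each $\alpha\in Q$, the boundaries of the simplices of $\T$ in $K_\alpha$ span $\partial C_d(K_\alpha)$;
\item[(ii)] no non-zero cycle is supported on $\T$.
\end{itemize}
\end{lemma}

\begin{proof}
For each $\alpha$, choose a set $\T_\alpha$ of $d$-simplices with label $\alpha$ whose boundaries form a basis of the quotient $\partial C_d(K_\alpha)/\partial C_d(K_{>\alpha})$. Let $\T$ be the union of the sets $\T_\alpha$. Property~(i) follows by downward induction on $\alpha$.

Suppose that $z\ne0$ is a cycle supported on $\T$. Let $\U$ be the upward closure of the set of labels appearing in $z$, and let $\alpha$ be a minimal element of $\U$. By Lemma~\ref{lem:upset}, $z=\partial e$ for some $e\in C_{d+1}(K_\U)$. Let $z_\alpha$ and $e_\alpha$ be the parts of $z$ and $e$ with label $\alpha$, and note that $z_\alpha\ne0$.

By the minimality of $\alpha$, a simplex of $K_\U$ with another label has no face with label $\alpha$. Hence $z_\alpha-\partial e_\alpha\in C_d(K_{>\alpha})$. Taking boundaries gives $\partial z_\alpha\in\partial C_d(K_{>\alpha})$, which contradicts the choice of $\T_\alpha$.
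\end{proof}

Let $\Delta$ be the full simplex with vertex set $Q$. A non-empty simplex $\sigma$ of $\Delta$ is a set of faces of $\N(\F)$, and their intersection $\bigcap\sigma$ is again an element of $Q$.

\begin{lemma}\label{lem:chainmap}
There is a chain map $f\colon C_\bullet(\Delta)\to C_\bullet(K)$, equal to the identity in degree $-1$ and to zero in degrees above $d$, such that
\begin{itemize}
\item[(i)] $f(\sigma)$ is supported in $K_{\bigcap\sigma}$ for every non-empty $\sigma$;
\item[(ii)] for every set $U\subseteq Q$ with at most $m$ elements, the chains $f(\sigma)$ with $\emptyset\ne\sigma\subseteq U$ span a space of dimension at most $(d+1)m^d$.
\end{itemize}
\end{lemma}

\begin{proof}
We define $f(\sigma)$ by induction on $\dim\sigma\le d$. The chain $f(\partial\sigma)$ is a cycle in the cone $K_{\bigcap\sigma}$, so it bounds a chain there, which we take as $f(\sigma)$. When $\dim\sigma=d$, Lemma~\ref{lem:basis}(i) allows us to choose this chain to be supported on $\T$.

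If $c$ is a $d$-cycle of $\Delta$, then $f(c)$ is a cycle supported on $\T$, so $f(c)=0$ by Lemma~\ref{lem:basis}(ii). In particular, extending $f$ by zero in degrees above $d$ gives a chain map.

For (ii), note that $U$ spans at most $m^d$ simplices in each of the dimensions $0,\dots,d-1$. In dimension $d$, the chain $f(c)$ depends only on $\partial c$, so the rank is again at most $m^d$.
\end{proof}

\subsection{A selection lemma}

For $U\subseteq Q$, let $V(U)$ be the set of vertices of those simplices of $K$ that appear in $f(\sigma)$ for some non-empty $\sigma\subseteq U$. This set grows with $U$. By Lemma~\ref{lem:chainmap}(i), each element of $V(U)$ is a face of $\N(\F)$ containing $\bigcap U$. Put $b=(d+1)!$ and $\eta=b^{-(d+1)}$.

\begin{lemma}\label{lem:selection}
Let $u_0,\dots,u_d$ be independent random elements of $Q$ with a common distribution. There is a $\beta\in Q$ that belongs to $V(\{u_0,\dots,u_d\})$ with probability at least $\eta$.
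\end{lemma}

\begin{proof}
Suppose not. For $\beta\in Q$ and $-1\le j\le d$, let $g_\beta(v_0,\dots,v_j)$ be the probability that
\[
\beta\in V(\{v_0,\dots,v_j,u_{j+1},\dots,u_d\}).
\]
Our assumption says that this is less than $\eta$ when $j=-1$.

A \emph{flag} of a $j$-simplex $t$ of $K$ is a sequence of faces $t_0\subset\dots\subset t_j=t$ with $\dim t_i=i$. If $j\le d$, then $t$ has at most $b$ flags. We choose an element $v_t\in Q$ for each non-empty simplex $t$ of dimension $j\le d$, so that every flag of $t$ satisfies
\begin{equation}\label{eq:flag}
g_\beta(v_{t_0},\dots,v_{t_j})<b^{j+1}\eta,\qquad\text{where }t_0=\{\beta\}.
\end{equation}
We proceed by increasing dimension. If $v_t$ is drawn from the given distribution, the left side of~\eqref{eq:flag} has expectation $g_\beta(v_{t_0},\dots,v_{t_{j-1}})<b^j\eta$. So its sum over all flags of $t$ has expectation less than $b^{j+1}\eta$, and some choice of $v_t$ works.

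The right side of~\eqref{eq:flag} is at most $1$. As $V$ is monotone, every flag therefore satisfies
\begin{equation}\label{eq:avoid}
\beta\notin V(\{v_{t_0},\dots,v_{t_j}\}),\qquad\text{where }t_0=\{\beta\}.
\end{equation}

For $v\in Q$, let $v*[v_0,\dots,v_j]=[v,v_0,\dots,v_j]$, which is zero if a vertex is repeated. This operator satisfies $\partial(v*c)=c-v*\partial c$. Hence the formulas $\varphi(\emptyset)=\emptyset$ and $\varphi(t)=v_t*\varphi(\partial t)$ define a chain map $\varphi$ from the $d$-skeleton of $K$ to $\Delta$. Every simplex appearing in $\varphi(t)$ has the form $\{v_{t_0},\dots,v_{t_j}\}$ for some flag of $t$.

Now $\varphi\circ f$ is a chain map from the acyclic complex $C_\bullet(\Delta)$ to itself. By the Hopf trace formula, the alternating sum of its traces is zero. Its trace in degree $-1$ is $1$, so some non-empty simplex $\sigma$ appears in $\varphi(f(\sigma))$. Thus there is a simplex $t$ such that $t$ appears in $f(\sigma)$ and $\sigma$ appears in $\varphi(t)$. Then $\sigma=\{v_{t_0},\dots,v_{t_j}\}$ for a flag of $t$, and all vertices of $t$ belong to $V(\sigma)$. This contradicts~\eqref{eq:avoid}.
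\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:leray}}

\begin{proof}[Proof of Theorem~\ref{thm:leray}(i)]
Let $\eps=1/\tau^*(\F)\le1$. An optimal fractional transversal gives a probability measure $\mu$ on $Q$ such that, for each $A\in\F$, the faces containing $A$ have total measure at least $\eps$.

We construct members $A_1,A_2,\dots$ of $\F$ and faces $\beta_1,\beta_2,\dots$ as follows. Let $A_i$ be any member that belongs to none of $\beta_1,\dots,\beta_{i-1}$. Let $\mu_i$ be $\mu$ conditioned on the faces containing $A_i$, and let $\beta_i$ be given by Lemma~\ref{lem:selection} for the distribution $\mu_i$. Then $\beta_i\in V(U)$ for some set $U$ of faces containing $A_i$, so $A_i\in\beta_i$. The process therefore stops after some number $T$ of steps, and the faces $\beta_1,\dots,\beta_T$ cover $\F$. In particular, $\tau(\F)\le T$.

Draw $d+1$ groups of $\lceil1/\eps\rceil$ faces each, all independently from $\mu$. Let $U$ be the set of faces drawn. It has at most $m=(d+1)\lceil1/\eps\rceil$ elements. Let $U_i$ consist of the faces of $U$ that contain $A_i$, and call $i$ \emph{good} if $\beta_i\in V(U_i)$.

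Each group includes a face containing $A_i$ with probability at least $1-1/e>1/2$. Given that all groups do, the first such faces in the $d+1$ groups are independent with distribution $\mu_i$. So $i$ is good with probability at least $2^{-(d+1)}\eta$. We fix a set $U$ for which at least $2^{-(d+1)}\eta\,T$ indices are good.

For each good $i$, choose a non-empty $\sigma_i\subseteq U_i$ and a simplex $t_i$ that appears in $f(\sigma_i)$ and has $\beta_i$ as a vertex. Let $j>i$ also be good. By Lemma~\ref{lem:chainmap}(i), all vertices of the simplices appearing in $f(\sigma_j)$ contain $A_j$. But $A_j\notin\beta_i$, so $t_i$ does not appear in $f(\sigma_j)$.

It follows that the chains $f(\sigma_i)$, for good $i$, are linearly independent. Lemma~\ref{lem:chainmap}(ii) now gives
\[
2^{-(d+1)}\eta\,T\le(d+1)m^d.
\]
Since $m\le2(d+1)\tau^*(\F)$, this completes the proof.
\end{proof}

\section{Acyclic families and Hadwiger--Debrunner numbers}\label{sec:applications}

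We end with the two applications announced in the introduction. Table~\ref{tab:bounds} compares Theorem~\ref{thm:convex} with the earlier bounds.

\begin{table}[ht]
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l||c|c||c|}
\hline
Dimension & Previous lower bound~\cite{BMN} & Our lower bound & Upper bound~\cite{Rubin2,Rubind}\\
\hline\hline
$d=2$ & $\eps^{-1}\log(1/\eps)$ & none & $\eps^{-3/2-\gamma}$\\
$d=3$ & $\eps^{-1}\log^2(1/\eps)$ & $\eps^{-3/2}$ & $\eps^{-2.558}$\\
$4\le d\le7$ & $\eps^{-1}\log^{d-1}(1/\eps)$ & $\eps^{-2}$ & $\eps^{-(d-1/2)}$\\
$8\le d\le12$ & $\eps^{-1}\log^{d-1}(1/\eps)$ & $\eps^{-3}$ & $\eps^{-(d-1/2)}$\\
$d\ge13$ & $\eps^{-1}\log^{d-1}(1/\eps)$ & $\eps^{-\lfloor(\sqrt{8d+17}-3)/2\rfloor}$ & $\eps^{-(d-1/2)}$\\
\hline
\end{tabular}
\caption{Bounds on $w_d(\eps)$, up to constant factors.}\label{tab:bounds}
\end{center}
\end{table}

\paragraph{Acyclic families.}
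Let $\Gamma$ be a locally arc-wise connected space whose open subsets all have trivial homology in dimension $d$ and higher, where $d\ge1$. Following~\cite{CGG}, a finite family of open subsets of $\Gamma$ is \emph{acyclic} if every connected component of every intersection of members has the rational homology of a point. If each such intersection has at most $r$ components, then the nerve is $(r(d+1)-1)$-Leray~\cite[Section~5.1]{CGG}. This is how the bound $r(d+1)$ on the Helly number is obtained there.

\begin{corollary}
Let $\F$ be an acyclic family of non-empty open subsets of such a space $\Gamma$. If every intersection of members has at most $r$ connected components, then
\[
\tau(\F)=O\bigl(\tau^*(\F)^{\,r(d+1)-1}\bigr),
\]
where the constant depends only on $r$ and $d$. For $r=1$, no smaller exponent is valid for all such spaces.
\end{corollary}

\begin{proof}
The bound is Theorem~\ref{thm:leray}(i). A good cover is acyclic with $r=1$, and the open subsets of a polyhedron of dimension $d-1$ have trivial homology in dimension $d$ and higher. So optimality follows from Theorem~\ref{thm:leray}(ii).
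\end{proof}

\noindent
For good covers in $\R^d$ itself, Theorem~\ref{thm:leray} places the optimal exponent between $\lceil d/2\rceil$ and $d$.

\paragraph{The $(p,q)$-theorem.}
Let $p\ge q\ge d+1$. A family has the \emph{$(p,q)$-property} if among any $p$ of its members some $q$ have a common point. The \emph{Hadwiger--Debrunner number} $\HD_d(p,q)$ is the largest transversal number of a finite family of non-empty convex sets in $\R^d$ with this property. It is finite by the theorem of Alon and Kleitman~\cite{AK}. Keller and Smorodinsky~\cite{KS} proved the planar lower bound $p^{1+\Omega(1/q)}$; see also Keller~\cite{Keller} for a recent improvement. The exponents below do not depend on $q$, and they tend to infinity with $d$.

\begin{corollary}
We have $\HD_3(p,q)=\Omega((p/q)^{3/2})$. If $s\ge2$ and $d\ge\frac{s(s+3)}2-1$, then $\HD_d(p,q)\ge c_s\,(p/q)^s$.
\end{corollary}

\begin{proof}
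We use the standard reduction to weak nets. Given a finite set $P\subset\R^d$, consider the convex hulls of its subsets of size at least $(q/p)|P|$. Any $p$ of them cover the points of $P$ at least $q|P|$ times in total, so some point lies in $q$ of them. Hence this family has the $(p,q)$-property, and $\HD_d(p,q)\ge w_d(q/p)$. Now apply Theorem~\ref{thm:convex}.
\end{proof}

\end{document}
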